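\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}(7)}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Rigidity and regularity of $G_2$- and $\Spin$-instantons at multiplicity one}
\author{Claude}
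\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth $G_2$-instanton on $\R^7$, or $\Spin$-instanton on $\R^8$, with gauge group $\SU(2)$ and with a plane of multiplicity one as a blow-down, is the pull-back of the BPST instanton. This follows from an Allard-type regularity theorem. The same theorem determines every blow-up limit, for all centres and scales, at a point where a sequence of $\SU(2)$-instantons bubbles with multiplicity one.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ carry a torsion-free $G_2$-structure $\varphi$ ($n=7$) or a torsion-free $\Spin$-structure $\Phi$ ($n=8$). A connection $A$ with curvature $F$ is an \emph{instanton} if
\[
*(F\wedge\varphi)=-F,\qquad\text{respectively}\qquad *(F\wedge\Phi)=-F .
\]
Donaldson--Thomas \cite{DT} and Donaldson--Segal \cite{DS} propose to define invariants by counting instantons. The main obstacle is that the moduli spaces are not compact.

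This is visible in the simplest explicit example. The $\SU(2)^3$-invariant $G_2$-instantons on the Bryant--Salamon spinor bundle of $S^3$ were classified by Stein--Turner \cite{ST}, and their moduli space has one non-compact end. Along it, the instantons of Clarke \cite{Cl} concentrate on the associative $3$-sphere and resemble a single BPST instanton on each normal fibre \cite{LO}. In this paper we show, with no symmetry assumption, that for gauge group $\SU(2)$ no other bubble can form at a point of multiplicity one.

\subsection*{Bubbling of instantons}

We normalise the energy so that the BPST instanton on $\R^4$ has energy one. By Tian \cite{Ti}, the energy measures $|F_i|^2\vol$ of a sequence of instantons with bounded energy subconverge, and the energy lost in the limit lies on a calibrated cycle of codimension four with integer multiplicities. At almost every point of this cycle, \emph{suitably chosen} blow-ups converge to anti-self-dual connections on the normal space, and these account for the lost energy \cite{Ti,NV}. Conversely, Walpuski \cite{Wa1,Wa2} constructs bubbling sequences from Fueter sections, as anticipated in \cite{DS,Ha}.

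These results leave open what happens at other centres and scales. Even when the limit is smooth and the cycle is a smooth submanifold of multiplicity one, they do not exclude the formation of genuinely $7$- or $8$-dimensional bubbles, or of singular cones, on a set of measure zero. In the K\"ahler case, degenerations can be studied with reflexive sheaves, see for instance \cite{Ch}. No such tool is available for exceptional holonomy.

\subsection*{Rigidity near a plane}

For minimal submanifolds, the corresponding question is answered by Allard's theorem \cite{Al}. Its analogue for the Allen--Cahn equation is Savin's theorem on De Giorgi's conjecture \cite{Sa}, reproved along Allard's lines by Wang \cite{Wn}. De Philippis--Halavati--Pigati \cite{DHP} treat codimension two: an entire minimiser of the abelian Higgs energy with density one at infinity is two-dimensional.

Codimension four has a new feature. Besides its centre $h\in\HH$, a BPST instanton has a size and a framing, which combine into a parameter $u\in(\HH\setminus0)/\pm1$. The size can collapse, and a linear term in $u$ cannot be removed by tilting the plane. Both phenomena occur if singularities are allowed. Li \cite{Li} constructs a Hermitian Yang--Mills connection on $\mathbb{C}^3$ with one singular point, modelled at infinity on one-instantons of size $|z|^{1/2}$ along a complex line. Moreover, pull-backs of the BPST instanton by Hopf maps $\R^8\setminus0\to S^4$ are cones of density one which come arbitrarily close to a Cayley plane.

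\subsection*{Main results and plan of the paper}

By a \emph{plane of multiplicity one} we mean the measure $\mathcal H^{n-4}\llcorner P$, for an associative or Cayley plane $P$. A \emph{blow-down} of a connection on $\R^n$ is a weak limit of the energy measures of its pull-backs by dilations $y\mapsto R_iy$, $R_i\to\infty$.

\begin{thmx}\label{A}
Let $A$ be a smooth $G_2$-instanton on $\R^7$, or $\Spin$-instanton on $\R^8$, with gauge group $\SU(2)$. If one blow-down of $A$ is a plane $P$ of multiplicity one, then $A$ is gauge equivalent to the pull-back of a BPST instanton on $P^\perp$.
\end{thmx}

No pointwise bound on the curvature is assumed.

\begin{thmx}\label{B}
Let $A_i$ be smooth $\SU(2)$-instantons on $M$ whose energy measures converge to a Radon measure $\nu$. Suppose that one tangent measure of $\nu$ at $y$ is a plane of multiplicity one. Let $y_i\to y$ and $r_i\to0$ be arbitrary, and rescale $A_i$ about $y_i$ by $1/r_i$. Then, along a subsequence, one of the following holds:
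\begin{enumerate}
\item the rescalings converge smoothly, up to gauge, to a flat connection;
\item they converge smoothly, up to gauge, to the pull-back of a BPST instanton;
\item their energy measures converge to an affine plane of multiplicity one.
\end{enumerate}
\end{thmx}

Both theorems follow from the next one. We state it in dimension eight, which covers dimension seven by passing to $\R\times M$. Let $\Phi_0$ be the flat structure on $\R^8$. A \emph{$\kappa$-instanton} on a domain in $\R^8$ is a smooth $\SU(2)$-instanton for a torsion-free structure $\Phi$ with $\|\Phi-\Phi_0\|_{C^{20}}\le\kappa$. For a Cayley plane $P$ with orthonormal basis $v_j$, the \emph{excess density} is $f_P=\sum_j|\iota_{v_j}F|^2$.

\begin{thmx}\label{C}
For every $\eta>0$ there is $\epsilon>0$ with the following property. Let $P_0$ be a Cayley plane and let $A$ be an $\epsilon$-instanton on $B_2$ with
\[
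\int_{B_2}|F|^2\le\tfrac32\,\mathcal H^4(P_0\cap B_2),\qquad \int_{B_2}\dist(\cdot,P_0)^2|F|^2\le\epsilon .
\]
Then for every $y\in B_1$ and every $r\le\frac12$ there is a Cayley plane $P$ with $r^{-4}\int_{B_r(y)}f_P\le\eta$.
\end{thmx}

The proofs use both the gauge group and the multiplicity, and we make no claim for higher rank or higher multiplicity.

After preliminaries in \S\ref{s2}, we approximate $A$ in \S\ref{s3} by a family of BPST instantons with Lipschitz parameters $(h,u)$. The use of a Lipschitz approximation and a Caccioppoli inequality follows \cite{Al,Wn,DHP}. Here the smoothness of $A$ enters through $\pi_4(S^3)$, which makes $u$ single-valued, and $\pi_6(S^3)$, which excludes the Hopf cones. In \S\ref{s4} we show that the excess grows more slowly than any power as the scale decreases. The remaining case is that of a nearly linear map $u=Sz$, for which the density is $1$ to second order in $S$. The main step, in \S\ref{s5}, is to show that the fourth-order term is at least $\frac5{36}|S|^4$. In \S\ref{s6} we combine this with the monotonicity formula.

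\section{$\Spin$ gauge theory}\label{s2}

\subsection{The flat structure}

Write points of $\R^8=\HH\oplus\HH$ as $y=(z,x)$, and let $e_0=1,e_1,e_2,e_3$ be the standard basis of $\HH$. We call $z$ horizontal and $x$ vertical, and call the sets $z=\mathrm{const}$ \emph{slices}. Let $\varpi_i$ and $\omega_i$ be the self-dual forms $\langle e_i\,\cdot,\cdot\rangle$ in $z$ and in $x$. Then
\[
\Phi_0=\vol_z+\vol_x-\sum_{i=1}^3\varpi_i\wedge\omega_i,\qquad *(F\wedge\Phi_0)=4\pi_7F-F .
\]
The group $\Spin$ is transitive on Cayley planes and contains right multiplication of $z$, or of $x$, by unit quaternions. We take $P_0=\{x=0\}$ and $f=f_{P_0}$. With $\partial_j=\partial/\partial z^j$, the instanton equation $\pi_7F=0$ reads
\begin{equation}\label{inst}
\langle F,\varpi_i\rangle=\langle F,\omega_i\rangle,\qquad \sum_{j=0}^3F(\partial_j,e_jY)=0\quad\text{for vertical }Y .
\end{equation}

On $\mathfrak{su}(2)=\im\HH$ we use the inner product $\frac1{4\pi^2}\mathrm{Re}(a\bar b)$, and we put $p=p(A)=-\langle F\wedge F\rangle$. Let $F_H$ and $F_V$ be the purely horizontal and purely vertical parts of $F$. Identifying $8$-forms with functions, an instanton satisfies
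\begin{equation}\label{alg}
|F_V^+|\le|F_H|,\qquad p\wedge\Phi_0=|F|^2,\qquad \tfrac12f\le|F|^2-p\wedge\vol_z\le\tfrac32f .
\end{equation}
All norms are Euclidean. For a $\kappa$-instanton, \eqref{inst} and \eqref{alg} hold up to errors $C\kappa|F|$ and $C\kappa|F|^2$. Magnifying a $\kappa$-instanton gives a $\kappa$-instanton.

\subsection{Standard estimates}

We use the following facts about $\kappa$-instantons, for $\kappa$ small and radii $r\le R\le1$; see \cite{Pr,Na,U1,Ti}.

\emph{Stationarity.} For a compactly supported vector field $Y$,
\begin{equation}\label{stat}
\int|F|^2\operatorname{div}Y-2\sum_{a,b}\langle\iota_aF,\iota_bF\rangle\partial_aY^b=O(\kappa)\int(|Y|+|\nabla Y|)|F|^2 .
\end{equation}

\emph{Monotonicity.} We have $r^{-4}\int_{B_r(y)}|F|^2\le(1+C\kappa)R^{-4}\int_{B_R(y)}|F|^2$.

\emph{Small energy regularity.} If $r^{-4}\int_{B_r}|F|^2$ is small, then its square root controls $r^2|F|$ on $B_{r/2}$. A bound $|F|\le Cr^{-2}$ on $B_r$ gives scale-invariant bounds for all derivatives on $B_{r/2}$, and smooth compactness modulo gauge.

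\emph{Small gauges.} On a fixed simply connected annular region or sphere, if $F$ is small in $C^k$ then there is a gauge in which $A$ is comparably small.

\subsection{Families of BPST instantons}\label{model}

Let $w=(h,u)$ be a function of $z$ with values in $\HH^2$. Where $u\ne0$, put
\[
X=x-h,\qquad\lambda=|u|,\qquad\rho^2=\lambda^2+|X|^2,\qquad q=u^{-1}X,\qquad A_w=\frac{\im(\bar q\,dq)}{1+|q|^2}.
\]
For linear $w$ this is an ansatz of ADHM type, as in \cite{CGK}. We call this the \emph{regular gauge}. The gauge transformation $q/|q|$ gives the \emph{singular gauge}, where the same formula holds with $q^{-1}$ in place of $q$. Both are radial gauges on each slice. The restriction $B$ of $A_w$ to a slice is the BPST instanton with centre $h$ and size $\lambda$.

In the regular gauge the curvature is $F_w=\lambda^2\rho^{-4}\,\bar\vartheta\wedge\vartheta$, where $\vartheta=dx-dh-du\,q$. Its vertical part is $F_B$, and $\iota_{\partial_j}F_w$ restricts on a slice to $\Psi(\partial_jw)$, where
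\[
\Psi(c)=-2\lambda^2\rho^{-4}\im\big(\overline{(c'+c''q)}\,dx\big),\qquad c=(c',c'')\in\HH^2 .
\]
Direct computation gives
\begin{equation}\label{Psi}
|\Psi(c)|\le C|c|\lambda\rho^{-3},\qquad \Psi(e_jc)(Y)=\Psi(c)(\bar e_jY),\qquad\|\Psi(c)\|_{L^2}^2=\tfrac12|c'|^2+|c''|^2=:\langle c,c\rangle_* .
\end{equation}
So the second equation of \eqref{inst} for $A_w$ is the \emph{Fueter equation} $\D w:=\sum_j\bar e_j\partial_jw=0$. In the singular gauge,
\begin{equation}\label{hor}
F_w(\partial_j,\partial_k)=2\rho^{-2}\im(\overline{\partial_ju}\,\partial_ku)+O(|\nabla w|^2\lambda\rho^{-3}).
\end{equation}

Let $d\mu=\frac6{\pi^2}(1+|q|^2)^{-4}d^4q$. This probability measure has finite third moment, and $\int|q|^2d\mu=2$. Since $p(A_w)=q^*\mu$,
\begin{equation}\label{avg}
\int p(A_w)\wedge\alpha=\int_\HH\Big(\int_{\operatorname{graph}(h+uq)}\alpha\Big)d\mu(q).
\end{equation}
For Lipschitz $w$, possibly with zeros of $u$, we take this as the definition of the closed current $p(A_w)\wedge\varpi_i$. Similarly, let $\nu_w$ be the image of $dz\otimes\mu$ under $(z,q)\mapsto(z,h+uq)$. Where $u\neq0$ it equals $|F_B|^2dy$.

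Every anti-self-dual $\SU(2)$-connection on $\R^4$ with energy in $(0,1]$ is a BPST instanton \cite{U2,AHS}. On a slice, let $D_A=d_A^*\oplus d_A^+$. We use the standard linear theory \cite{AHS,DK,LM}: the decaying solutions of $D_B\xi=0$ are exactly the forms $\Psi(c)$, the operator $D_B$ has no indicial roots in $(-3,0)$, and $d_B^*d_B$ maps the H\"older space of weight $\frac12$ onto that of weight $-\frac32$. Modulo the image of $d_B$, the forms $\Psi(c)$ represent translations and dilations of $B$.

\section{Lipschitz approximation}\label{s3}

\begin{definition}
Fix a constant $\Lambda$. A $\kappa$-instanton on $B_{30}$ is \emph{$E$-flat} if $\kappa\le E^{10}$, $\int_{B_{30}}|x|^2|F|^2\le E$, and $\int_{B_r(y)}|F|^2\le\Lambda r^4$ for every ball contained in $B_{30}$.
\end{definition}

The number $E$ is always small, and constants may depend on $\Lambda$. We write $a\la b$, or $a=O^*(b)$, if for each $\eta>0$ we have $|a|\le E^{-\eta}b$ once $E$ is sufficiently small, uniformly in $A$.

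Let $A$ be $E$-flat, and put $\bb=E+\int_{B_{30}}|F|$. Then $\bb\le C\sqrt E$ by Cauchy--Schwarz. Small energy regularity and the mean value inequality give, for each $t>0$ and $E$ small,
\begin{equation}\label{outer}
|\nabla^kF|\le C_{t,k}\,\bb\qquad\text{on }B_{29}\cap\{|x|\ge t\}.
\end{equation}
From now on slices are truncated at $|x|=10$. Let $e(z)$ be the integral of $f$ over the slice if $|z|\le10$, and $0$ otherwise. For $Y=(0,x)$ the integrand in \eqref{stat} is $2f$. Taking $Y=\phi_1(z)^2\phi_2(x)^2(0,x)$ with cut-off functions $\phi_i$, we obtain
\begin{equation}\label{cacc}
\int e\le CE .
\end{equation}
By \eqref{outer}, the integral of $p$ over a slice is $k+O(E)$ for an integer $k$ independent of $z$, the \emph{charge}. By \eqref{alg},
\begin{equation}\label{slice}
\int_{\rm slice}|F|^2=k+O(e+E).
\end{equation}
Since $dp=0$, for any compactly supported $\phi(x)$ we have
\begin{equation}\label{closed}
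\Big|\nabla_z\int_{\rm slice}\phi\,p\Big|\le C\int_{\rm slice}|\nabla\phi|\sqrt f\,|F| .
\end{equation}

\emph{Until the end of \S\ref{s5} we assume $k=1$.} Define the maximal functions
\[
\m_r(z)=E+\sup_{s>r}s^{-4}\int_{B_s(z)}e,\qquad\m=\m_0 .
\]
We use the weak-type inequality, and the usual consequence of Poincar\'e's inequality:
\begin{gather}
|\{z'\in B_{3r}(z):\m(z')>t\}|\le Cr^4\,\m_r(z)/t,\label{weak}\\
\Big|g(z)-\fint_{B_t(z)}g\Big|\le Ct\sup_{s\le t}\fint_{B_s(z)}|\nabla g| .\label{tele}
\end{gather}

\subsection{The bubble on a good slice}

\begin{lemma}\label{bubble}
For each $\epsilon>0$ there is $\delta>0$ such that, if $|z|\le3$ and $\m(z)\le\delta$, there are $h\in\HH$ and $\lambda>0$ with $|h|^2+\lambda^2\le C\m(z)$ and the following properties.
\begin{enumerate}[\normalfont(i)]
\item After rescaling about $(z,h)$ by $1/\lambda$, the connection is $\epsilon$-close in $C^{10}(B_{1/\epsilon})$, up to gauge, to the pull-back of the standard BPST instanton.
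\item With $X=x-h$ and $\rho^2=\lambda^2+|X|^2$, we have $\rho^2|F(z',x)|\le\epsilon+C\lambda^2\rho^{-2}$ for $|z'-z|\le2\rho$ and $|X|\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n(z')=\int_{\rm slice}\phi|x|^2p$, where $\phi$ is a cut-off equal to $1$ on $|x|\le5$. Then $\int_{\rm slice}|x|^2|F|^2=n+O(e+E)$, and \eqref{closed} gives $|\nabla n|\le C\sqrt e\,(|n|+e+E)^{1/2}$. So $g=(n^2+\m(z)^2)^{1/4}$ satisfies $|\nabla g|\le C(\sqrt e+e/\sqrt{\m(z)})$. By \eqref{tele} with $t=1$,
\begin{equation}\label{height}
\int_{\{z\}\times B_{10}}|x|^2|F|^2\le C\m(z).
\end{equation}

Consider a sequence with $\m(z)\to0$. Let $r(y)$ be the largest $r\le1$ with $\sup_{B_r(y)}|F|\le r^{-2}$. Minimise $r$ over $\{z\}\times\bar B_5$. By \eqref{slice}, \eqref{height} and \eqref{outer}, the minimum tends to $0$ and is attained in $|x|\le1$. Rescale about the minimum point so that the minimum becomes $1$. Then $f\to0$ in $L^1_{\rm loc}$, so by \eqref{alg} and \eqref{closed} the limiting energy measure is invariant under horizontal translations. Its density is bounded on the slab $|z|<1$, hence everywhere. By small energy regularity the connections subconverge smoothly. The limit is not flat, and it is pulled back from an anti-self-dual connection of energy at most $1$, by \eqref{slice}. This proves (i), and \eqref{height} gives the bound on $h$ and $\lambda$.

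It remains to prove (ii) where $|X|=t\in[K\lambda,1]$, with $K$ large. Let $\phi$ be a cut-off equal to $1$ on $|X|\le t/4$ and supported in $|X|\le t/2$. Write $o(1)$ for quantities that are small when $K$ is large and $\delta$ is small. By (i), $\int\phi\,p\ge1-o(1)$ on the slice over $z$. By \eqref{closed} and \eqref{tele}, the same is true on average over $B_{3t}(z)$. By \eqref{slice}, the energy in $B_{3t}(z)\times\{t/2\le|X|\le5\}$ is therefore $o(1)t^4$, and small energy regularity applies.
\end{proof}

Fix a small $\delta_0$, to be decreased in Proposition~\ref{structure}, and put
\[
G=\{|z|\le3:\m(z)\le\delta_0\},\qquad U=\bigcup_{z\in G}B_{\lambda(z)}(z).
\]
On each slice over $U$, the function $|F_V|$ has a unique maximum point, which is non-degenerate. From now on $h$ denotes this point, and $\lambda$ is defined by $|F_V|=|F_B|$ there. Lemma~\ref{bubble} remains true with this choice. Identify $\Lambda^-$ with $\im\HH$ using $d\bar x\wedge dx$. The \emph{central frame} is the frame of the adjoint bundle at $(z,h(z))$ in which $F_V^-$ is a positive symmetric matrix. All of these depend smoothly on $z\in U$.

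By \eqref{outer} we can fix an \emph{outer frame} of the principal bundle over $\{|z|\le4,\ \frac12\le|x|\le3\}$, in which $|A|\le C\bb$. Transport the central frame along the segment from $X=0$ to $X=1$, and express the result in the outer frame. This defines a map $R:U\to\SO(3)$. For $A_w$, with the singular gauge as outer frame, the same construction gives $h$, $|u|$ and $\mathrm{Ad}(\bar u/|u|)$.

\begin{lemma}\label{top}
There is a smooth $u:U\to\HH$ with $|u|=\lambda$ and $R=\mathrm{Ad}(\bar u/\lambda)$. On any $3$-sphere contained in $U$, the map $u/\lambda$ does not have degree $\pm1$.
\end{lemma}

\begin{proof}
The adjoint action includes $\SO(3)$ in the space of based maps $S^3\to S^3$. The induced map $\pi_k(\SO(3))\to\pi_{k+3}(S^3)$ is non-zero on a generator for $k=1$ \cite{Wh} and for $k=3$ \cite{Sm}. So it is enough to show that $R$ is null-homotopic in this space, on each compact subset of $U$.

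A trivialisation over the sphere $|X|=t$ in a slice defines a based map $S^3\to\SU(2)$, as follows. Given $\theta\in S^3$, transport radially from $X=t$ to the centre, then out to $X=t\theta$, and return by the trivialisation. Express the resulting automorphism in the outer frame, transported along the segment from $X=1$ to $X=t$. A constant change of trivialisation does not affect this map.

Fix $K$ large. For $t\in[K\lambda,1]$, the curvature on the sphere is small by Lemma~\ref{bubble}. So the lowest eigenspace of $\nabla_A^*\nabla_A$ on the associated quaternionic line bundle is a quaternionic line, spanned by a nowhere vanishing section. This gives a trivialisation, canonical up to a constant, and hence a based map $\gamma_{z,t}$ which is continuous in $(z,t)$.

At $t=K\lambda$ the trivialisation is close to the singular gauge of the BPST instanton, so $\gamma_{z,t}$ is uniformly close to $R(z)$. At $t=1$ it is close to the outer frame. Now extend $h$ from the compact subset to a small continuous function on $\bar B_4$. Since $A$ is smooth everywhere, the based map defined by the outer frame makes sense for all $z\in\bar B_4$, and is continuous there. As $\bar B_4$ is contractible, the claim follows.
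\end{proof}

We put $w=(h,u)$ on $U$.

\subsection{Comparison with the model}

For $z\in G$ write $\m=\m(z)$ and
\[
\Gamma(z)=\{(z',x):|z'-z|\le\rho,\ |X|\le2\},\qquad\w=\m\rho^{-2}+\bb\rho^{-1/2},
\]
where $X$ and $\rho$ are defined by $w(z)$. Note that $\bb\lambda\le C\m$.

\begin{lemma}\label{cone}
On $\Gamma(z)$, for $k\le5$,
\[
|\nabla^kF|\le C\rho^{-2-k},\qquad|\nabla^k\iota_{\partial_j}F|\le C\sqrt\m\,\rho^{-2-k},\qquad|\nabla^kF_H|\le C(\m\rho^{-2}+\bb)\rho^{-k}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{bubble}. The Bochner formula gives
\[
\nabla^*\nabla F_{ab}=\pm2\sum_c[F_{ac},F_{bc}]+O(\kappa\rho^{-4}).
\]
For $a$ horizontal this is a linear equation for $\iota_aF$. Since $\int_{B_s(y)}f\le C\m\max(s,\rho)^4$ for $y\in\Gamma(z)$ and $s\le1$, the second bound follows.

If $a$ and $b$ are both horizontal, the sum is $O(f)$. When $\kappa=0$, Kato's inequality gives $-\Delta|F_H|\le Cf$ everywhere, so
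\[
|F_H|(y)\le C\int_{B_1(y)}\frac{f(y')}{|y-y'|^6}\,dy'+C\int_{B_1(y)}|F_H|\le C(\m\rho^{-2}+\bb).
\]
Here we use the second bound on $B_{c\rho}(y)$ and sum over dyadic shells outside it. Interior estimates then bound the derivatives.

When $\kappa>0$, use the metric of $\Phi$, and let $\sigma$ be the components of $F_H$ in a horizontal orthonormal frame. Then $\nabla^*\nabla\sigma=O(f+\kappa|F|)+\nabla^*\beta$ with $|\beta|\le C\kappa|F|$. For $S=(|\sigma|^2+\kappa^2)^{1/2}$ we have $\langle\nabla\sigma,\nabla(\sigma/S)\rangle\ge S|\nabla(\sigma/S)|^2$, and therefore
\[
-\Delta S\le C(f+\kappa|F|+\kappa|F|^2)-\operatorname{div}\langle\beta,\sigma/S\rangle .
\]
By the energy bound, the additional terms contribute at most $C\kappa\rho^{-2}$ to the potential.
\end{proof}

\begin{prop}\label{structure}
If $\delta_0$ is small and $z\in G$, then $|\nabla w|^2+|\D w|\le C\m$ at $z$. On the slice $|X|\le2$, with $A$ in the radial gauge defined by the central frame and $A_w$ in the regular gauge,
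\[
|F-F_w|\le C\w,\qquad|F_w|\le C(\lambda^2\rho^{-4}+\m\rho^{-2}).
\]
\end{prop}

\begin{proof}
\emph{Step 1: the equations on the slice.} For a constant vector $Y$, let $\xi_Y$ be the restriction of $\iota_YF$ to the slice, and write $\xi_j=\xi_{\partial_j}$. The Bianchi identity gives $d_A^+\xi_Y=\nabla_YF_V^+$. For vertical $Y$, it also expresses $d_A^*\xi_Y$ in terms of $\nabla F_V^+$. For horizontal $Y$, the Yang--Mills equation expresses $d_A^*\xi_Y$ in terms of $\nabla F_H$. By \eqref{inst} and Lemma~\ref{cone},
\begin{equation}\label{Dxi}
|\nabla^kD_A\xi_Y|\le C\w\rho^{-1-k},\qquad k\le4 .
\end{equation}

Choose $c_j$ so that $\xi_j-\Psi(c_j)$ is $L^2$-orthogonal on $|X|\le\lambda$ to every $\Psi(c)$. Then $|c_j|\le C\sqrt\m$. Let $\zeta$ be the collection of one-forms $\xi_j-\Psi(c_j)$ and $\iota_Y(F_V-F_B)$, with $Y$ running through a vertical basis. We claim that
\[
N:=\sup_{|X|\le2}|\zeta|/\w\le C .
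\]
In the radial gauge, $a=A-B$ satisfies $a=\int_0^1s\,\iota_X(F_V-F_B)(sX)\,ds$, so $|a|\le CN\rho\,\w\log(2\rho/\lambda)$. Since $D_B$ annihilates $\Psi(c_j)$ and $\iota_YF_B$,
\begin{equation}\label{Dzeta}
\rho|D_A\zeta|\le C\w\Big(1+N\frac\lambda\rho\log\frac{2\rho}\lambda\Big).
\end{equation}

\emph{Step 2: the neck.} Fix $T$ large. For $|X|\ge1/T$, \eqref{outer} gives $|\zeta|\le C_T\w$. Suppose that $K\lambda\le t=|X|\le1/T$. On the annulus $t/T\le|X|\le Tt$ there is a gauge with $t|A|=o(1)$, where $o(1)$ is small when $K$ is large and $\delta_0$ is small. Apply the fundamental solution of the flat operator, which is $O(|x|^{-3})$, to a cut-off of $\zeta$ on this annulus. The inner cut-off contributes at most $CT^{-3}N\w(t/T)$, and the outer one at most $CN\w(Tt)$. With \eqref{Dzeta} we get
\[
|\zeta|\le\big(CT^{-1/2}N+C_T(1+o(1)N)\big)\w .
\]
So we can fix $T$ and $K$ such that, if $N$ is large and $\delta_0$ is small, the supremum is attained in $|X|\le K\lambda$.

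\emph{Step 3: the core.} Suppose that $N\to\infty$ along a sequence with $\m\to0$. Rescale so that $\lambda=1$, and divide $\zeta$ and $a$ by $N\w(0)$. By \eqref{Dxi}, the integral formula for $a$ and elliptic estimates, they subconverge in $C^2_{\rm loc}$ on $\R^4$. The limit of $\zeta$ is non-zero by Step 2, and is $O(\rho^{-1/2})$.

The limit of $\xi_j-\Psi(c_j)$ lies in the kernel of $D_B$, so it vanishes by the orthogonality condition. The limit $\alpha$ of $a$ is in radial gauge, and
\[
d_B^+\alpha=0,\qquad d_B\alpha=O(\rho^{-1/2}),\qquad\alpha=O(\rho^{1/2}).
\]
Moreover $D_B\iota_Yd_B\alpha=O(|\alpha||F_B|)=O(\rho^{-7/2})$. The linear theory of \S\ref{model} improves these bounds to $d_B\alpha=O(\rho^{-5/2})$ and $\alpha=O(\rho^{-1})$, with corresponding bounds on derivatives. After gauge fixing, it then gives $\alpha=\iota_YF_B+d_B\phi$, where $Y$ generates a translation and dilation.

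The definitions of $h$ and $\lambda$ force $\langle d_B\alpha,F_B\rangle$ and its gradient to vanish at the origin, so $Y=0$. The radial gauge then makes $\phi$ constant. The choice of central frame makes $[F_B(0),\phi]$ symmetric, so $\phi=0$. Hence the limit of $\zeta$ vanishes, a contradiction.

This proves $N\le C$. By elliptic estimates, we also have $|\nabla^k\zeta|\le C\m\lambda^{-2-k}$ on $|X|\le\lambda$ for $k\le3$.

\emph{Step 4: the derivative of $w$.} Let $\tilde w$ be the affine map with $\tilde w(z)=w(z)$ and $\partial_j\tilde w=c_j$. The derivatives of $h$ and $\lambda$, and the covariant derivative of the central frame, are smooth functions of the vertical $2$-jets of $F_V$ and $\xi_j$ at the centre, because $\nabla_jF_V=d_A\xi_j$. By Step 3 they differ from those for $A_{\tilde w}$ by $O(\m)$, $O(\m)$ and $O(\m/\lambda)$ respectively.

The derivative of the holonomy $R$ has three terms: the covariant derivative of the central frame, the connection form in the outer frame, and the integral of $F(\partial_j+\partial_jh,\partial_t)$ along the segment. So it differs from that for $A_{\tilde w}$ by at most
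\[
C\Big(\m/\lambda+\bb+\int_0^1(\w+\m|F_B|)\,dt\Big)\le C\m/\lambda .
\]
Thus $\partial_jw=c_j+O(\m)$. This gives $|\nabla w|^2\le C\m$ and, with Lemma~\ref{cone} for the horizontal components, the curvature bounds. Finally, \eqref{inst} and \eqref{Psi} give $\Psi(\sum\bar e_jc_j)=O(\w)$, so $\D w=O(\m)$.
\end{proof}

\begin{cor}\label{lip}
The map $w|_G$ extends to a $C$-Lipschitz map $w$ on $\bar B_3$, with
\begin{equation}\label{wbound}
|\nabla w|^2+|\D w|\le C\min(1,\m)\quad\text{almost everywhere}.
\end{equation}
On each slice over $G$,
\begin{equation}\label{L1}
\int_{|X|\le2}\Big(\big||F|^2-|F_B|^2\big|+\sum_i|(p(A)-p(A_w))\wedge\varpi_i|\Big)dx\la\m .
\end{equation}
\end{cor}

\begin{proof}
Lemma~\ref{bubble} and the formula for the derivative of $R$ give $|\nabla w|\le C$ on $U$. So let $z,z'\in G$ satisfy $d=|z-z'|\ge\frac12\max(\lambda(z),\lambda(z'))$. Then $|u(z)-u(z')|\le4d$. Also $|F|\ge cd^{-2}$ at $(z',h(z'))$, so Lemma~\ref{cone} for $\Gamma(z)$ forces $|h(z)-h(z')|\le Cd$. Hence $w|_G$ is Lipschitz, and a bounded Lipschitz extension satisfies \eqref{wbound}.

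On $\rho\le\lambda/E$, we get \eqref{L1} by integrating the bounds of Proposition~\ref{structure}, losing a factor $\log(1/E)$. In particular this region carries energy at least $1-O^*(\m)$. By \eqref{slice}, the rest of the slice carries energy $O^*(\m)$. There $|F_B|^2+|p(A_w)\wedge\varpi_i|\le C\lambda^2\rho^{-6}$, whose integral is $O(E^2)$.
\end{proof}

\section{The excess at small scales}\label{s4}

\begin{prop}\label{morrey}
Fix $K\ge1$ and let $|z|\le2$. Then $\m_{E^K}(z)\la E$. If $|u(z)|\ge E^K$, then $\m(z)\la E$.
\end{prop}

\begin{proof}
Fix $\eta\in(0,\frac1{100})$ and put $M=E^{1-\eta}$, $\sigma=E^{2\eta}$ and $r_*=\max(E^K,|u(z)|/\sigma)$. We claim that
\begin{equation}\label{claim}
r\ge r_*\ \text{ and }\ \m_r(z)\le M\qquad\Longrightarrow\qquad\fint_{B_r(z)}e\la E^{1-\eta/2}.
\end{equation}
By \eqref{cacc} we may assume $r\le\frac1{100}$.

\emph{Step 1: preliminary bounds.} By \eqref{weak} and \eqref{wbound}, the averages of $|\D w|^{8/5}$ and $|\nabla w|^8$ over $B_s(z)$ are at most $CM$ for $r\le s\le1$. Also $\int_{B_1(z)}|\nabla w|\le C\sqrt E$. Write $w$ on $B_1(z)$ as the sum of a solution of the Fueter equation and the convolution of $\D w$ with the fundamental solution. Apply the Calder\'on--Zygmund inequality on $B_{4r}(z)$ and sum over dyadic shells outside it. This gives
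\begin{equation}\label{CZ}
\Big(\fint_{B_{2r}(z)}|\nabla w|^{8/5}\Big)^{5/8}\la\sqrt E+M^{5/8}.
\end{equation}
Put $x_0=h(z)$ and $d=|x-x_0|$. Morrey's inequality bounds the oscillation of $w$ on $B_{3r}(z)$ by $CM^{1/8}r$. So $|h-x_0|+|u|\le2\sigma r$ there.

By \eqref{weak}, each point of $B_{2r}(z)$ lies within $\sigma^2r$ of a point $z''$ with $\m(z'')\le CM\sigma^{-8}$. Applying Lemma~\ref{cone} and Proposition~\ref{structure} at $z''$, we find
\begin{equation}\label{ptw}
|F_H|\le C(M\sigma^{-8}d^{-2}+\sqrt E),\qquad|F|\le C\sigma^2r^2d^{-4}\qquad\text{on }B_{2r}(z)\times\{4\sigma r\le d\le3r\}.
\end{equation}

\emph{Step 2: a Caccioppoli inequality.} Let $\phi$ be a cut-off equal to $1$ on $B_r(z)\times B_r(x_0)$ and supported in $B_{2r}(z)\times B_{2r}(x_0)$. Put $\beta=-\sum\varpi_i\wedge\omega_i$. By \eqref{alg},
\[
\tfrac12\int\phi f\le\int\phi\,p\wedge\vol_x+\int\phi\,(p-p(A_w))\wedge\beta+\int\phi\,p(A_w)\wedge\beta+C\kappa r^4 .
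\]
In the first two terms we integrate by parts, using the primitives $\frac14\iota_{x-x_0}\vol_x$ and $-\frac12\sum\varpi_i\wedge\iota_{x-x_0}\omega_i$.

The first term is at most $Cr^{-1}\int_{\operatorname{supp}\phi}d\,|F_H|\sqrt f$. Splitting at $d=4\sigma r$ and using \eqref{ptw}, this is at most $C(\sigma M+M^{3/2}\sigma^{-8}+\sqrt{ME})r^4$.

The second term is bounded by the integral over $B_{2r}(z)$ of
\[
I(z')=\frac Cr\int_{d\le2r}d\,\sum_i|(p-p(A_w))\wedge\varpi_i|\,dx .
\]
If $\m(z')\le\sqrt\sigma$, we use $d\le\rho+2\sigma r$, \eqref{L1} and Proposition~\ref{structure} to get
\[
I\la\sigma\m+\frac1r\int_{\rho\le4r}\rho\,(\lambda^2\rho^{-4}\w+\w^2)\,dx\la\sqrt\sigma\,\m+E .
\]
On the other slices $I\le C\sigma(1+e)$. For $p$ this follows from \eqref{slice} and \eqref{ptw}. For $p(A_w)$ it follows from \eqref{avg}, since only the third moment of $\mu$ is involved. These slices lie over a set of measure at most $CMr^4/\sqrt\sigma$. Since $\sqrt\sigma M=E$, the second term is $O^*(Er^4)$.

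For the third term we use \eqref{avg}. Let $g=h+uq$, and let $\bar g$ be its mean over $B_{2r}(z)$. Then $g^*\omega_i=\frac12d\,\omega_i(g-\bar g,dg)$, and $\phi(\cdot,g)$ has gradient at most $C(1+|q|)/r$. Integrating by parts and using the Sobolev--Poincar\'e inequality and \eqref{CZ}, we bound the third term by
\[
\frac Cr\int_{B_{2r}(z)}|w-\bar w||\nabla w|\le Cr^4\Big(\fint_{B_{2r}(z)}|\nabla w|^{8/5}\Big)^{5/4}\la(E+M^{5/4})r^4 .
\]
Altogether, $\int_{B_r(z)\times B_r(x_0)}f\la E^{1-\eta/2}r^4$.

\emph{Step 3: conclusion.} The hypotheses of \eqref{claim} hold at every radius $s\ge r$, and so do \eqref{ptw} and Step 2. The mean value inequality for $\iota_{\partial_j}F$ therefore gives $f\la E^{1-\eta/2}d^{-4}$ over $B_r(z)$ wherever $d\ge r$. Integrating in $x$ loses a factor $\log(1/r)\le K\log(1/E)$. This proves \eqref{claim}.

The function $r\mapsto\m_r(z)$ is continuous, and it is less than $M$ for $r\ge1$. By \eqref{claim} it cannot reach $M$ at any $r\ge r_*$. So $\m_{r_*}(z)\le M$, which settles the case $|u(z)|\le\sigma E^K$.

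Otherwise $\m_{c|u(z)|}(z)\le C\sigma^{-4}M$, for a small fixed $c$. By \eqref{weak} there is $z'\in B_{c|u(z)|}(z)$ with $\m(z')\le C\sigma^{-4}M$, and $\lambda(z')\ge\frac12|u(z)|$ because $w$ is Lipschitz. Lemma~\ref{cone} at $z'$ gives $e\la\sigma^{-4}M$ on $B_{c|u(z)|}(z)$. Hence $\m(z)\la E^{1-9\eta}$. As $\eta$ is arbitrary, the proposition follows.
\end{proof}

We record three consequences, valid for $z,z'\in B_1$ and $E^{20}\le s\le\frac12$. First, \eqref{weak} and \eqref{wbound} give
\begin{equation}\label{cont}
\fint_{B_s(z)}\min(1,\m)\la E,\qquad|w(z)-w(z')|\la\sqrt E\,|z-z'|+E^{20}.
\end{equation}
Second, using \eqref{L1} over $G$ and \eqref{slice} elsewhere, the total variation satisfies
\begin{equation}\label{TV}
\big\||F|^2dy-\nu_w\big\|\big(B_s(z)\times B_1\big)\la Es^4 .
\end{equation}
Third, every $z\in B_1$ lies within $E^{20}$ of a point where $\m\la E$. So if $|w(z)|\le\varrho$ and $\varrho\ge E^5$, Lemma~\ref{cone} and Proposition~\ref{structure} give
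\begin{equation}\label{far}
|F(z,x)|\la\varrho^2|x|^{-4}+E|x|^{-2}+\bb|x|^{-1/2}\qquad\text{for }4\varrho\le|x|\le1 .
\end{equation}

\section{The density near a plane}\label{s5}

Fix a smooth non-increasing function $\chi\ge0$, constant on $[0,\frac12]$ and supported in $[0,1)$, with $\int_{\R^4}\chi(|z|)dz=1$. Define
\begin{gather*}
\Theta(r)=r^{-4}\int\chi(|y|/r)|F|^2,\qquad
\mathcal R(r)^2=r^{-5}\int|y|\,|\chi'(|y|/r)|\,|\iota_{y/|y|}F|^2,\\
H(r)=\min_P\ r^{-6}\int\chi(|y|/r)\dist(y,P)^2|F|^2,
\end{gather*}
where $P$ ranges over Cayley planes through the origin. Taking $Y=\chi(|y|/r)y$ in \eqref{stat} gives
\begin{equation}\label{mono}
r\Theta'(r)=2\mathcal R(r)^2+O(\kappa).
\end{equation}

\begin{prop}\label{key}
Given $c>0$ there is $c'>0$ such that the following holds for small $E$. Let $A$ be $E$-flat of charge one, with $\sup_{B_{E^{20}}}|F|\ge E^{-40}$, and put $t=E^{3/2}$.
\begin{enumerate}[\normalfont(i)]
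\item For $r\in[t,2t]$ we have $|H(r)-H(t)|\le E^{4/3}$.
\item If $H(t)\ge cE$, then $\Theta(t)\ge1+c'E^2-E^{9/10}\mathcal R(t)$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Choice of scale and gauge}

Let $y_0$ be a point where the curvature is as large as in the hypothesis. Apply Lemma~\ref{cone} at a point of $G$ within $E^{20}$ of its projection. This shows that $\rho(y_0)\le CE^{20}$, so $|w(0)|\le CE^{20}$. By \eqref{cont}, $|w|\la E$ on $B_{60\sqrt E}$.

Magnify by $E^{-1/2}$. For each $\eta>0$, \eqref{far} gives $|F|\la E^{1-2\eta}|x|^{-4}$ on $B_{30}\cap\{|x|\ge4E^{1/2-\eta}\}$. Using the energy bound on the remaining tube, we find that $\int|x|^2|F|^2\la E$ and $\int|F|\la E$. So the magnified connection is $E'$-flat for some $E'$ with $E\le E'\la E$, and it has charge one by \eqref{TV}.

\emph{We apply \S\ref{s3} and \S\ref{s4} afresh to this connection}, keeping the same notation. Now $t=E$, and
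\[
\bb\la E,\qquad|w(z)|\la\sqrt E\,|z|+E^{19}.
\]
On $V=\{|z|<1:\lambda>E^{10}\}$ we have $\m\la E$, by Proposition~\ref{morrey}. So $V\subset G$, and $\w\la E\rho^{-2}$ there.

Over $V$, identify the bundles of $A$ and $A_w$ on $|X|=1$ by matching the outer frame with the singular gauge. Extend this identification to $0<|X|\le1$ by radial parallel transport. We claim that $a=A-A_w$ satisfies
\begin{equation}\label{a}
|a|\la E/|X| .
\end{equation}
For the identification of Proposition~\ref{structure}, the vertical part of the difference of connections is $O^*(E/\rho)$. For the new one, it is $O^*(E)$ on $|X|=1$. By the definition of $u$, the two identifications agree at $X=1$, for the appropriate lift of the central frame. So they differ by a radially parallel gauge transformation $g$ with $|g-1|\la E$. Hence $|F-F_w|\la E\rho^{-2}$ in the new identification too. Integrating $\iota_X(F-F_w)$ inwards from $|X|=1$, on the angular vectors and on $\partial_j+\partial_jh$, gives \eqref{a}.

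The new identification is singular along the graph of $h$, but is smooth in polar coordinates about it. This produces no boundary terms below. The only possible contribution is in the Chern--Simons form, where it is a multiple of the degree of $g$ on a small sphere, and this degree is zero.

\begin{lemma}\label{correct}
There is a Lipschitz map $\hat w$ on $B_1$ with
\[
|\hat w-w|\la E\lambda,\qquad|\D\hat w|\la E^{3/2}+\min(1,\m)\mathbf 1_{\{\lambda\le3E^{10}\}} .
\]
\end{lemma}

\begin{proof}
Let $\phi(X)$ be a cut-off equal to $1$ on $|X|\le\frac12$ and supported in $|X|<1$. Let $a_V$ be the vertical part of $a$. Define $v:V\to\HH^2$ by
\[
\langle v,c\rangle_*=\int\phi\,\langle a_V,\Psi(c)\rangle\,dx .
\]
By \eqref{Psi} and \eqref{a}, $|v|\la E\lambda$. The mixed component of $F-F_w$ is
\[
\xi_j-\Psi(\partial_jw)=\nabla^{A_w}_ja_V-d_B\big(a(\partial_j)\big)+[a(\partial_j),a_V].
\]
Pair this with $\phi\Psi(c)$, for $|c|=1$, and integrate over the slice. The explicit formulae give $|\nabla_j^{A_w}(\phi\Psi(c))|\le C|\nabla w|\rho^{-3}$, so the first term on the right contributes $\partial_j\langle v,c\rangle_*+O^*(E^{3/2})$. As $d_B^*\Psi(c)=0$, the second contributes $O^*(E\lambda)$. The third contributes $O^*(E^2)$. Thus
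\[
\int\phi\,\langle\xi_j,\Psi(c)\rangle\,dx=\langle\partial_j(w+v),c\rangle_*+O^*(E^{3/2}).
\]
Replace $c$ by $e_jc$ and sum over $j$. By \eqref{inst} and \eqref{Psi} the left side becomes $O(\kappa)$, so $|\D(w+v)|\la E^{3/2}$ on $V$. Take $\hat w=w+\psi(\lambda/E^{10})v$, where $\psi=0$ on $[0,2]$ and $\psi=1$ on $[3,\infty)$. The term containing $\nabla\psi$ is $O^*(E^{3/2})$, and on $\{\lambda\le2E^{10}\}$ we use \eqref{wbound}.
\end{proof}

\subsection{Linear approximation}

Let $v$ be a Lipschitz map on $B_1$ and let $s\le\frac14$. The fundamental solution of $\D$ gives a linear map $L$ with $\D L=0$ and
\begin{equation}\label{pot}
\sup_{B_s}|v-v(0)-Lz|\le C\Big(s^2\sup|v|+\sup_{z\in B_s}\int_{B_{2s}}\frac{|\D v(z')|}{|z-z'|^3}\,dz'+s^2\int_{B_1\setminus B_{2s}}\frac{|\D v(z')|}{|z'|^5}\,dz'\Big).
\end{equation}
For $v=w$ and $t\le s\le\sqrt E$, the right side is $O^*(Es)$, by \eqref{wbound} and \eqref{cont}. The linear maps at consecutive dyadic scales then differ by $O^*(E)$. So there is a single Fueter map $L=(T,S)$, with $|L|\la\sqrt E$, such that
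\begin{equation}\label{first}
|h-Tz|+|u-Sz|\la Es\quad\text{on }B_s,\qquad t\le s\le\sqrt E .
\end{equation}
Let $\ell$ be the Hilbert--Schmidt norm of $S$.

\begin{proof}[Proof of Proposition~\ref{key}(i)]
Rescale so that $t=1$. By \eqref{TV}, the quantity minimised in $H(r)$ is $O^*(E)$ for $P_0$, and the minimising plane is the graph of a map $Q$ with $|Q|\la\sqrt E$. Consider any such graph.

The region $|x|\ge E^{1/4}$ contributes $O^*(E^{3/2})$, by \eqref{far}, and the same is true for $\nu_w$. On the remaining region $\dist^2\le CE^{1/2}$, so by \eqref{TV} we may replace $|F|^2$ by $\nu_w$ with error $O^*(E^{3/2})$. With the same error, we may replace $\chi(|y|/r)\dist^2$ by $\chi(|z|/r)|x-Qz|^2$, and $w$ by $Lz$. Since $\int q\,d\mu=0$ and $\int|q|^2d\mu=2$, the result is $c_0(|T-Q|^2+2\ell^2)$, for a constant $c_0>0$ depending only on $\chi$.

The Cayley planes form a submanifold of the Grassmannian which is invariant under $Q\mapsto-Q$, and whose tangent space at $P_0$ consists of the Fueter maps. So there is a Cayley plane with $Q=T+O(|T|^3)$. Hence
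\begin{equation}\label{Hl}
H(r)=2c_0\ell^2+O^*(E^{3/2}),\qquad t\le r\le2t.\qedhere
\end{equation}
\end{proof}

From now on we assume $H(t)\ge cE$. By \eqref{Hl}, $\ell^2\ge c''E$ for some $c''>0$.

\begin{lemma}\label{linear}
After changing $L$ by $O^*(E)$, and multiplying $z$ on the right by a unit quaternion, we have $\D L=0$, $Se_0=0$ and $|w-Lz|\la E^{3/2}t$ on $B_{4t}$.
\end{lemma}

\begin{proof}
The equation $\sum\bar e_jSe_j=0$ holds in every orthonormal basis. So the largest singular value of $S$ is at most the sum of the others, and two singular values are comparable to $\ell$. By \eqref{first}, for $t\le s\le\sqrt E$ the set $\{\lambda\le3E^{10}\}\cap B_s$ lies within $O^*(\sqrt E\,s)$ of a $2$-plane.

Apply \eqref{pot} to $\hat w$ with $s=4t$, using Lemma~\ref{correct} and covering these tubes by balls on which \eqref{cont} holds. In the first integral, the tube contributes at most
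\[
\sum_{\varrho\le Ct\text{ dyadic}}\varrho\,E\min\big(1,Et^2/\varrho^2\big)\la E^{3/2}t ,
\]
up to a factor $O^*(1)$. In the second integral, the average of $|\D\hat w|$ on shells of radius at most $\sqrt E$ is $O^*(E^{3/2})$, and the larger shells contribute $O^*(t^2\sqrt E)$. Since $t=E$, the right side of \eqref{pot} is $O^*(E^{3/2}t)$. So is $|\hat w-w|$ on $B_{4t}$. This proves the estimate.

Suppose that the smallest singular value of $S$ exceeds $2t^{-1}(\sup_{B_t}|u-Sz|+E^{10})$. Then $\partial B_t\subset V$, and $u/\lambda$ has degree $\pm1$ on $\partial B_t$, contrary to Lemma~\ref{top}. So the smallest singular value is $O^*(E^{3/2})$. After right multiplication, $|Se_0|\la E^{3/2}$. Replace $Se_0$ by $0$ and adjust $Se_1$ to restore the Fueter equation.
\end{proof}

Write $S_j=Se_j$, and let $n$ be a unit quaternion orthogonal to the image of $S$. The Fueter equation says that $e_j\mapsto S_j\bar n$ is a symmetric trace-free endomorphism of $\im\HH$. Its eigenvalues satisfy
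\begin{equation}\label{eig}
\sum l_i^2=\ell^2,\qquad\sum_{j<k}l_jl_k=-\frac{\ell^2}2,\qquad\sum_{j<k}l_j^2l_k^2=\frac{\ell^4}4,\qquad(l_1l_2l_3)^2\le\frac{\ell^6}{54}.
\end{equation}

\subsection{The fourth-order term}

Rescale so that $t=1$, and write $\chi$ for $\chi(|y|)$. The bound \eqref{a} is scale-invariant, and now $|w|\la\sqrt E$ and $|w-Lz|\la E^{3/2}$ on $B_4$. Let $A_L$ be the conical model connection defined by $z\mapsto Lz$. From here on $X$, $\lambda$ and $\rho$ refer to $A_L$.

\begin{lemma}\label{cone-density}
We have $\displaystyle\int\chi\,p(A_L)\wedge\Phi_0\ge1-\frac{\ell^4}9-O^*(E^{5/2})$.
\end{lemma}

\begin{proof}
For a Fueter map $Q$, let $1-\gamma(Q)$ be the value of $\Phi_0$ on an oriented orthonormal basis of its graph. By \eqref{avg}, the integral equals $1-\int\gamma(T+Sq)\,d\mu(q)$, where $Sq$ is the map $z\mapsto(Sz)q$.

As noted above, the graph of $Q$ is within $O(|Q|^3)$ of a Cayley plane. So $\gamma$ vanishes to sixth order at $0$, and $|\nabla\gamma|\le C\min(1,|Q|^5)$. Dropping $T$ therefore changes the integral by at most
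\[
C|T|\int\min\big(1,|L|^5(1+|q|)^5\big)d\mu\la E^{5/2}.
\]
Put $s=|q|^2$. By \eqref{eig}, the form $\Phi_0$ pulls back on the graph of $Sq$ to $(1+\frac12s\ell^2)\vol_z$, while the square of the volume element is
\[
\prod(1+sl_i^2)=(1+\tfrac12s\ell^2)^2+s^3(l_1l_2l_3)^2 .
\]
So $\gamma(Sq)\le\frac12s^3(l_1l_2l_3)^2(1+\frac12s\ell^2)^{-2}$. In terms of $s$, the measure $\mu$ is $6s(1+s)^{-4}ds\le6s^{-3}ds$. Hence $\int\gamma(Sq)\,d\mu\le6(l_1l_2l_3)^2/\ell^2\le\ell^4/9$.
\end{proof}

We must avoid the set where $u$ is small. Let $\theta(z)$ be a cut-off which vanishes for $|Sz|\le E^{5/4}$ and equals $1$ for $|Sz|\ge2E^{5/4}$. The support of $1-\theta$ lies within $CE^{3/4}$ of a $2$-plane, so on $B_1$
\begin{equation}\label{theta}
\int(1-\theta)\le CE^{3/2},\qquad\int|\nabla\theta|\la E^{3/4},\qquad\int_{\operatorname{supp}\theta}\lambda^{-2}\la E^{-1}.
\end{equation}
Cover this tube by balls of radius $E^{3/4}$ and apply \eqref{TV}. This gives
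\[
\int(1-\theta)\chi|F|^2=\int(1-\theta)\chi(|z|)\,dz+O^*(E^{5/2}).
\]
By \eqref{avg}, the same formula holds with $p(A_L)\wedge\Phi_0$ in place of $|F|^2$. Here we use $Se_0=0$, which gives $|\det(T+Sq)|\le|T||T+Sq|^3$. Therefore
\begin{equation}\label{split}
\Theta(1)=\int\chi\,p(A_L)\wedge\Phi_0+\int\theta\chi\,(p(A)-p(A_L))\wedge\Phi_0+O^*(E^{5/2}).
\end{equation}

For connections $A^0$ and $A^1=A^0+a$ over the support of $\theta$, the Chern--Simons formula and Stokes' theorem give
\begin{equation}\label{CS}
\int\theta\chi\,(p(A^1)-p(A^0))\wedge\Phi_0=\sum_{k=0,1}\int\big\langle d(\theta\chi)\wedge a,\ 4\pi_7F^k-F^k\big\rangle+O\Big(\int|d(\theta\chi)||a|^3\Big).
\end{equation}
We apply this twice, passing through a corrected model. For $(ijk)$ cyclic put $m_i=2\im(\bar S_jS_k)$, and in the singular gauge define
\[
A'=A_L+b,\qquad b=\frac1{2\rho^2}\sum_{i=1}^3m_i\,\langle e_iX,dX\rangle .
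\]
This is again a cone, so $\iota_yF'=0$.

\begin{lemma}\label{gain}
On $B_1\cap\operatorname{supp}\theta$ we have $|\pi_7F'|\la E\lambda\rho^{-3}+E^{3/2}\rho^{-2}$. Moreover,
\[
\int\theta\chi\,(p(A')-p(A_L))\wedge\Phi_0=\frac{\ell^4}4+O^*(E^{9/4}).
\]
\end{lemma}

\begin{proof}
Since $\D L=0$, only the horizontal part of $F_L$ contributes to $\pi_7F_L$. As $|\varpi_i-\omega_i|^2=4$, \eqref{hor} gives
\begin{equation}\label{pi7}
4\pi_7F_L=\rho^{-2}\sum_im_i(\varpi_i-\omega_i)+O^*(E\lambda\rho^{-3}).
\end{equation}
The vertical part of $db$ has inner product
\[
m_i(2\rho^{-2}-|X|^2\rho^{-4})=m_i\rho^{-2}+O^*(E\lambda^2\rho^{-4})
\]
with $\omega_i$. This cancels the main term of \eqref{pi7}. The other components of $db$, and $b\wedge b$, are $O^*(E^{3/2}\rho^{-2})$. In the singular gauge $|A_L|\la\lambda|X|^{-1}\rho^{-1}$, and $|b|\la E|X|\rho^{-2}$, so $[A_L\wedge b]=O^*(E\lambda\rho^{-3})$. This proves the first claim.

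Now apply \eqref{CS} with $a=b$. On each slice, $\|b\|_{L^2}\la E$ and $\|b\|_{L^3}^3\la E^3$. For both connections, $\pi_7F$ and $\iota_{\partial_j}F$ are $O^*(\sqrt E)$ in $L^2$ on each slice. So by \eqref{theta} the terms containing $d\theta$ are $O^*(E^{9/4})$.

In the terms containing $d\chi$, the full curvatures drop out because both connections are cones. The term $\pi_7F'$ and the error in \eqref{pi7} contribute $O^*(E^{5/2})$. Finally,
\[
\langle d\chi\wedge b,\varpi_i-\omega_i\rangle=-\frac{\chi'(|y|)}{2|y|}\,\frac{|X|^2}{\rho^2}\,m_i+O^*(E^{3/2}\rho^{-1}).
\]
Up to $O^*(E^{9/4})$, the integral is therefore
\[
-\frac12\sum_i|m_i|^2\int\frac{\chi'(|y|)}{|y|\,|x|^2}\,dy=\pi^2\sum_i|m_i|^2\int\chi(|z|)\,dz=\sum_{j<k}|S_j\wedge S_k|^2 .
\]
The last step uses the factor $1/4\pi^2$ in the inner product. By \eqref{eig}, the sum equals $\ell^4/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}(ii)]
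Over the support of $\theta$ we have $|w-Lz|\la E^{3/2}$, which is much smaller than $\lambda\ge E^{5/4}$. Identify the bundles of $A_w$ and $A_L$ by parallel transport along the linear homotopy from $Lz$ to $w$. Along this homotopy, the map $q$ has velocity at most $C|w-Lz|(1+|q|)/\lambda$ and differential at most $C(1+|q|)/\lambda$. The curvature of the BPST instanton is $O((1+|q|)^{-4})$. So $|A_w-A_L|\le C|w-Lz|\rho^{-2}$. With \eqref{a}, the difference $a=A-A'$ satisfies
\[
|a|\la\frac E{|x-h|}+\frac{E^{3/2}}{\rho^2}.
\]
On each slice of $B_1$ over the support of $\theta$, it follows that
\[
\|a\|_{L^2}\la E,\qquad\|a\|_{L^3}^3\la E^3+E^{9/2}\lambda^{-2}\la E^2,\qquad\int|a||\pi_7F'|\la E^{5/2}.
\]

Apply \eqref{CS} to $A'$ and $A$. As in Lemma~\ref{gain}, the terms containing $d\theta$ are $O^*(E^{3/4}(E^{3/2}+E^2))$. Among the terms containing $d\chi$, the cubic one is $O^*(E^3)$ by \eqref{theta}. The term with $\pi_7F$ is $O(\kappa)$, that with $\pi_7F'$ is $O^*(E^{5/2})$, and that with $F'$ vanishes. The remaining term is
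\[
\Big|\int\theta\,\langle d\chi\wedge a,F\rangle\Big|\la E\,\mathcal R(1).
\]
Combining this with \eqref{split} and Lemmas~\ref{cone-density} and~\ref{gain}, we obtain
\[
\Theta(1)\ge1+\frac5{36}\ell^4-O^*(E)\,\mathcal R(1)-O^*(E^{9/4}).
\]
Since $\ell^2\ge\frac12c''E$ after the change in Lemma~\ref{linear}, this proves (ii).
\end{proof}

\section{Regularity and rigidity}\label{s6}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that the theorem fails for some $\eta$, for connections $A_i$ with $\epsilon_i\to0$, on balls $B_{r_i}(y_i)$. Monotonicity gives uniform density bounds on compact subsets of $B_2$. By \eqref{cacc} and \eqref{slice}, applied on small balls, we may assume that $f\to0$ in $L^1_{\rm loc}$ and that the energy measures converge to $k\mathcal H^4\llcorner P_0$. The energy bound gives $k\in\{0,1\}$. In view of small energy regularity, we must have $k=1$, $r_i\to0$ and $\dist(y_i,P_0)\to0$.

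Translate $y_i$ to the origin. Then $H_i\to0$ and $\Theta_i\to1$ locally uniformly on $(0,\frac12]$. By monotonicity,
\begin{equation}\label{le1}
\sup_{r\le1/2}\Theta_i(r)\le1+o(1)\qquad\text{as }i\to\infty .
\end{equation}

Fix $E$ small, depending on $\eta$. There is a constant $c_1>0$ such that, for large $i$, if $H_i(60s)\le c_1E$ then $A_i$ becomes $E$-flat after magnification by $1/s$ and a rotation in $\Spin$. By \eqref{cacc}, this cannot happen at $s=r_i$. Let $s_i$ be the largest radius in $(0,\frac12]$ with $H_i(s_i)=c_1E$. Then $s_i\ge60r_i$ and $s_i\to0$.

For $s_i/60\le s\le1/120$, the magnification by $1/s$ is $E$-flat, and its charge is within $CE$ of $\Theta_i(s)$. By continuity in $s$, the charge is always one. Proposition~\ref{morrey} at the scale $s_i/60$ shows that $r_i\le E^{21}s_i/60$. Since $f_P\le2|F|^2$, we also have $\sup_{B_{r_i}}|F_i|\ge c\sqrt\eta\,r_i^{-2}$. So all of these magnifications satisfy the hypotheses of Proposition~\ref{key}.

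Let $N=\lfloor\frac12c_1E^{-1/3}\rfloor$. For large $i$, the proposition applies with $t$ equal to any radius in $[s_i,2^Ns_i]$. By part (i), $H_i\ge\frac12c_1E$ on this interval. Take $c=\frac12c_1$ and put
\[
W=1+c'E^2-\Theta_i .
\]
Then $W\le E^{9/10}\mathcal R_i$ by part (ii), while $W\ge\frac12c'E^2$ by \eqref{le1}. For large $i$, \eqref{mono} gives
\[
tW'\le-E^{-9/5}W^2,\qquad\text{that is,}\qquad t\,(1/W)'\ge E^{-9/5}.
\]
Integrating over the interval, we get $E^{-9/5}N\log2\le2/(c'E^2)$. So $N\le CE^{-1/5}$, which is false for small $E$.
\end{proof}

In the next two proofs we may assume $n=8$. Indeed, a $G_2$-instanton pulls back to an instanton on $\R\times M$ for $\Phi=dt\wedge\varphi+*\varphi$, and the Cayley planes containing $\partial_t$ are the products of $\R$ with associative planes.

\begin{proof}[Proof of Theorem~\ref{A}]
For each $\eta$, the rescalings converging to the given blow-down eventually satisfy the hypotheses of Theorem~\ref{C}. Hence $\min_{P'}\int_{B_R}f_{P'}=0$ for every $R$, where $P'$ ranges over Cayley planes. By compactness there is one plane $P'$ with $f_{P'}\equiv0$.

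So $A$ is pulled back from a connection on $P'^\perp$, which is anti-self-dual by \eqref{inst}. Comparing with the blow-down shows that $P'=P$ and that this connection has energy one. It is therefore a BPST instanton.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Given $\eta$, the hypothesis on $\nu$ provides a small ball about $y$ on which, after magnification, $A_i$ satisfies the hypotheses of Theorem~\ref{C} for all large $i$. As $\eta$ is arbitrary, the rescaled connections satisfy $\min_P\int_{B_R}f_P\to0$ for each $R$. Along a subsequence, $f_P\to0$ in $L^1_{\rm loc}$ for a single Cayley plane $P$.

By \eqref{alg} and \eqref{closed}, the limiting energy measure is a product $(\mathcal H^4\llcorner P)\otimes\nu_0$, where $\nu_0$ is a measure on $P^\perp$. By monotonicity, $\nu_0$ has mass at most one.

If $\nu_0$ has no atom, small energy regularity gives smooth convergence. The limit is pulled back from an anti-self-dual connection of energy at most one, so (1) or (2) holds. If $\nu_0$ has an atom, blow up about it along a diagonal sequence. Then \eqref{cacc} and \eqref{slice} show that the mass of the atom is an integer. So $\nu_0$ is a unit point mass, and (3) holds.
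\end{proof}

\end{document}
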